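\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand\bbR{\mathbb R}
\newcommand\bbH{\mathbb H}
\newcommand\bbS{\mathbb S}
\newcommand\eps{\varepsilon}
\newcommand\pa{\partial}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\dv{\operatorname{div}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\cX{\mathcal X}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Heat invariants and resonances]{Heat invariants, unique continuation and resonances on non-compact manifolds}
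\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In low dimensions the first three heat invariants detect constant curvature. From dimension seven on, the positivity behind this fact is lost. We replace it by a property of the whole sequence of heat invariants, valid in every dimension: if they grow no faster than those of a real analytic metric, then the curvature is quasi-analytic along geodesics. We deduce that every non-flat compactly supported perturbation of the Euclidean metric in odd dimension has infinitely many resonances, and that in every dimension hyperbolic space is determined by its resonances among its compact perturbations. No assumption is made on the size, conformal class, topology or geodesic flow of the perturbation.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

On a smooth Riemannian manifold of dimension $n\ge2$, the heat kernel of the non-negative Laplacian has an expansion on the diagonal,
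\[
 H_t(x,x)\sim(4\pi t)^{-n/2}\sum_{k\ge0}u_k(x)\,t^k .
\]
When the manifold is closed, the numbers $a_k=\int u_k$ are its {\bf heat invariants}. When it is not, they have to be measured against a model.

\begin{Definition}
Let $X_0$ be a complete, connected, non-compact manifold of constant curvature $\kappa$. A Riemannian manifold $X$ is a {\bf compact perturbation} of $X_0$ if there are compact connected domains $K\subset X$ and $K_0\subset X_0$, with smooth boundary, such that the closures of $X\setminus K$ and $X_0\setminus K_0$ are isometric. Its {\bf relative heat invariants} are
\[
 a_k(X,X_0)=\int_Ku_k-\int_{K_0}u_k .
\]
We call $X_0$ {\bf closable} if each of its compact subsets has a neighborhood that embeds isometrically in a closed $n$-manifold of curvature $\kappa$.
\end{Definition}

The basic examples are $\bbR^n$ and $\bbH^n$. By Scott's criterion \cite{Scott}, a cover of a closed hyperbolic manifold is closable whenever it corresponds to a separable subgroup. This includes all convex cocompact hyperbolic surfaces, and the quotients of $\bbH^n$ by convex cocompact subgroups of torsion-free cocompact arithmetic lattices of simplest type \cite{BHW}.

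In this paper we ask whether spectral invariants can tell that $X$ has constant curvature. On surfaces with funnels and cusps, Albin, Aldana and Rochon \cite{AAR1} built a determinant from the renormalized heat trace and showed that, suitably normalized, it singles out the hyperbolic metric in a conformal class. The compactness theorem of Osgood, Phillips and Sarnak \cite{OPS} has also been carried over to non-compact surfaces \cite{BP,AAR2}, and recently to closed three-manifolds \cite{LWZ}. Much less is known in high dimensions. The reason can be seen in the formula
\[
 a_2=\frac1{360}\int\big(5R^2-2|\Ric|^2+2|\Rm|^2\big),
\]
whose integrand is positive definite for $n\le5$, semi-definite for $n=6$ and indefinite for $n\ge7$; see Tanno \cite{Tanno}.

The same obstacle appears in the most basic question about resonances, namely whether there are any. A non-zero real potential in $C_c^\infty(\bbR^n)$, $n$ odd, has infinitely many \cite{SBZ}. For metrics, results of this kind were obtained by S\'a Barreto and Tang \cite{SBT} and by Tang \cite{Tang}. They require the dimension to be low, or the metric to be conformally flat or close to the Euclidean one (compare \cite{Kuwabara}). To our knowledge the general case has remained open. Our main results, Theorems~\ref{thm:rigid} and \ref{thm:res}, are the following.
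\begin{itemize}
\item {\em If $n$ is odd, a compact perturbation of $\bbR^n$ with finitely many resonances is isometric to $\bbR^n$.}
\item {\em For every $n$, a compact perturbation of $\bbH^n$ whose resonances are those of $\bbH^n$, up to finitely many, is isometric to $\bbH^n$.}
\item {\em For every $n$, a compact perturbation of a closable $X_0$ has constant curvature if all but finitely many of its relative heat invariants vanish.}
\end{itemize}

The vanishing of heat invariants does not by itself control the curvature. The product of the unit sphere $\bbS^3$ with a closed hyperbolic three-manifold has $a_k=0$ for every $k\ge1$. What we show is that the heat invariants control {\em regularity}, up to the threshold of unique continuation. A real analytic metric on a closed manifold satisfies
\begin{equation}\label{growth}
 |a_k|\le A^{k+1}k!\qquad\text{for some $A$ and all $k\ge0$.}\tag{$*$}
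\end{equation}
Theorem~\ref{thm:qa} says that, conversely, a smooth metric satisfying \eqref{growth} obeys
\[
 |\nabla_{\dot\gamma}^{\,j}\Rm|\le(Cj\log j)^j,\qquad j\ge2,
\]
along every unit speed geodesic $\gamma$. This is Denjoy's quasi-analytic class. In particular such a metric has constant curvature as soon as it does on an open set.

The closest earlier results of this type concern Sobolev regularity or one space dimension. The top order part of $a_k$ is a definite quadratic form in $\nabla^{k-2}\Ric$ \cite{OPS,BGO,Avramidi}. Smith and Zworski \cite{SmZ} characterized the Sobolev regularity of a potential through its heat trace. Trubowitz \cite{Trubowitz} showed that the spectrum of Hill's operator detects analyticity of the potential. Here we have to compare the top order part of $a_k$ with all the other terms as $k\to\infty$, and a loss of a factor $C^k$ with $C>1$ would ruin the argument.

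To avoid such a loss we expand around a nearby analytic metric. Section~\ref{sec:an} collects the estimates needed for that metric. In Section~\ref{sec:second} we show that the second variation of $a_k$ is definite, with weight $\frac{k!}{(2k)!}\xi^{2k}$ at frequency $\xi$, up to powers of $k$. In Section~\ref{sec:higher} we bound the higher variations by the same weight, losing only a power of $k$ for each factor. The geometric input is that a closed curve of length $L$ lies in a ball of radius $L/4$, and that this remains true, with the same constant, for complexified geodesic polygons. In Section~\ref{sec:qa} these estimates turn an analytic approximation with error $\delta$ into one with error $\exp(-\delta^{-c})$, and two such steps give quasi-analyticity. The last section contains the applications to resonances.

\begin{Remark}
We do not prove that \eqref{growth} implies real analyticity, although we expect that it does. Nor do we obtain a lower bound for the resonance counting function.
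\end{Remark}

\section{Heat kernels of analytic metrics}\label{sec:an}

In Sections~\ref{sec:an}--\ref{sec:qa}, $M$ is a closed connected $n$-manifold. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $n$, and $\norm{\cdot}$ is the $L^2$ norm.

\subsection{Uniformly analytic metrics}

\begin{definition}
A metric $g_0$ on $M$ is {\bf uniformly analytic} if its injectivity radius is at least $1$ and $|\nabla^j\Rm|\le j!$ for all $j\ge0$.
\end{definition}

Fix such a metric. By the Jacobi equation, its coefficients in normal coordinates extend holomorphically, with uniform bounds, to a complex ball of radius $c$. So do the exponential map, parallel transport and the squared distance $d^2$. Conversely, suppose that every point is the center of a chart in which a metric is holomorphic and close to the identity matrix on a complex ball of radius $r$. Then the metric becomes uniformly analytic when multiplied by $Cr^{-2}$.

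Let $\Delta$ be the scalar Laplacian of $g_0$. On tensors of rank at most two, let $\Lambda=(\nabla^*\nabla)^{1/2}$. If $\Lambda\phi=\xi\phi$, then $e^{s\xi}\phi(x)$ solves an analytic elliptic system that does not involve $\xi$. Hence all eigensections extend holomorphically to complex balls of the same radius $c$ \cite{MN}.

An {\bf amplitude} is a formal series $A=\sum_{b\ge0}t^bA_b(x,x')$ of two-point tensors that are holomorphic in a complex $c$-neighborhood of the diagonal and satisfy $|A_b|\le C^{b+1}b!$ there. Near the diagonal, the heat kernel of $\nabla^*\nabla$ has an expansion, which may be differentiated,
\begin{equation}\label{parametrix}
 H_t(x,x')\sim(4\pi t)^{-n/2}e^{-d^2/4t}\,U(t,x,x'),\qquad U_0(x,x)=\operatorname{Id},
\end{equation}
and $U$ is an amplitude. This is Hadamard's estimate \cite{Hadamard}. Indeed, after $U_0$ is factored out, the transport equations read $U_b(v)=\int_0^1s^{b-1}(LU_{b-1})(sv)\,ds$ with $L$ holomorphic of order two. Cauchy's inequality on $b$ nested balls then bounds $U_b$ by $(Cb^2)^b/b!$. In particular analytic metrics satisfy \eqref{growth}.

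\subsection{Gaussian pairings}
Give the unit sphere bundle $SM$ its Liouville measure, with fibers of mass one, and pull tensors back to $SM$. Covariant differentiation along the geodesic flow is a skew-adjoint operator $\cX$. For $k\ge1$ and a large constant $D$, put
\[
 [f]=\norm{\cX^kf}+(Dk)^k\norm f .
\]
The spectral theorem gives
\begin{equation}\label{interp}
 \norm{\cX^if}\le(Dk)^{i-k}[f],\qquad0\le i\le k.
\end{equation}
We write $(x)_j=x(x+1)\cdots(x+j-1)$ and $\gamma_k=(n/2)_k/(1/2)_k\ge1$.

For an amplitude $A$ with values in bilinear forms and $0<\alpha\le1$, let $I_k$ be the coefficient of $t^k$ in the Laplace expansion of
\[
 (4\pi\alpha t)^{-n/2}\iint e^{-d^2/4\alpha t}\,A\big(f(x),f'(x')\big)\,dx\,dx' .
\]

\begin{lemma}\label{lem:pair}
Suppose that $A_0(x,x)$ is parallel and that $D$ is large enough. Then, for smooth $f$ and $f'$,
\[
 \Big|I_k-(-\alpha)^k\frac{\gamma_k}{k!}\int_{SM}A_0(\cX^kf,\cX^kf')\Big|
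 \le\frac CD\,\frac{\gamma_k}{k!}\,[f][f']\sum_{b=0}^k12^{-b}\alpha^{k-b}.
\]
\end{lemma}

\begin{proof}
Write $x'=\exp_x(sv)$ with $|v|=1$. Absorb parallel transport and the Jacobian into $A$, and expand $A_b=\sum_ls^lA_{b,l}(x,v)$. Cauchy's inequality along the geodesic gives $|\cX^iA_{b,l}|\le C^{1+b+l+i}\,b!\,i!$. With $j=k-b$, integration in $s$ yields
\[
 I_k=\sum_{b=0}^k\sum_{l=0}^{2j}\frac{(4\alpha)^j(n/2)_j}{(2j-l)!}\int_{SM}A_{b,l}(f,\cX^{2j-l}f').
\]
The term $b=l=0$ is the stated main term. In the others, move $\lfloor j-l/2\rfloor$ derivatives off $f'$ by integrating by parts. By Leibniz' rule and \eqref{interp}, the integral is at most
\[
 C^{1+b+l}\,b!\sum_{i\ge0}(Ck)^i(Dk)^{-2b-l-i}[f][f'].
\]
Since $(n/2)_k\ge b!\,(n/2)_j$, the coefficient in front of it is at most $\alpha^j\gamma_k(2k)^{2b+l}/(k!\,b!)$. The product is at most $C(C/D)^{2b+l}\alpha^{k-b}\gamma_k[f][f']/k!$. Now sum over $(b,l)\ne(0,0)$.
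\end{proof}

For $\alpha=1$, $A=U$ and $f'=f$ we have $I_k=(-1)^k\norm{\Lambda^kf}^2/k!$. Hence, for large $D$,
\begin{equation}\label{compare}
 \norm{\Lambda^kf}^2\le2\gamma_k[f]^2,\qquad
 \norm{\cX^kf}\le2\norm{\Lambda^kf}+(Ck)^k\norm f .
\end{equation}

\subsection{Holomorphic extension}
We use the Grauert tubes of \cite{GS,LS}, but only locally. In complexified normal coordinates centered at $z\in M$, every small complex point is uniquely of the form $x=\exp_{x'}(iv)$ with $x'$ real and $v\in T_{x'}M$ small. We call $\hgt(x)=|v|$ its {\bf height}. The function $\hgt^2$ is real analytic, with uniform bounds, and
\begin{equation}\label{height}
 \hgt(x)^2=|\operatorname{Im}x|^2+O(|x|^3).
\end{equation}

\begin{lemma}\label{lem:gauss}
Let $\gamma$ be a real unit speed geodesic with $\gamma(0)=z$, and let $\zeta\in\mathbb C$ be small. Then $\hgt(\gamma(\zeta))=|\operatorname{Im}\zeta|$. At $\gamma(\zeta)$, the differential of $\hgt^2$ vanishes on the complex bilinear orthogonal complement of $\dot\gamma(\zeta)$.
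\end{lemma}

\begin{proof}
The first claim is the definition. Varying $\gamma$ among real unit speed geodesics, we see that $d(\hgt^2)$ kills $J(\zeta)$ for every real normal Jacobi field $J$. Write $\zeta=s+is'$. In a parallel frame,
\[
 J(\zeta)=J(s)+is'\dot J(s)+O(s'^2)\big(|J(s)|+|s'\dot J(s)|\big).
\]
So these vectors fill the complement if $s'\ne0$. If $s'=0$, then $d(\hgt^2)=0$.
\end{proof}

The next lemma is a crude but uniform version of a theorem of Boutet de Monvel \cite{BdM}. We say that $f$ has {\bf frequency at most} $\xi$ if it is a sum of eigensections of $\Lambda$ with eigenvalues at most $\xi$. Set
\[
 f^*_y(z)=\sup\{|f(x)|:\ \hgt(x)\le y,\ |x|\le2y\},
\]
where $x$ ranges over the chart centered at $z$.

\begin{lemma}\label{lem:ext}
If $f$ has frequency at most $\xi$, with $\xi\ge1$, and $0<y\le c$, then
\[
 \norm{f_y^*}\le C(1+y\xi)^ne^{y\xi}\norm f,\qquad
 \sup f_y^*\le C\xi^ne^{y\xi}\norm f .
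\]
\end{lemma}

\begin{proof}
In a parallel frame, $f(\exp iyv)=\sum_j(iy)^j\cX^jf/j!$. By \eqref{compare}, its norm in $L^2(SM)$ is at most $Ce^{y\xi}\norm f$. So the integral of $|f|^2$ over $\{\hgt\le y\}$ is at most $Cy^ne^{2y\xi}\norm f^2$.

Apply the mean value inequality on complex balls of radius $s=y/(1+y\xi)$. It bounds $f_y^*(z)^2$ by $Cs^{-2n}$ times the integral of $|f|^2$ over the part of $\{\hgt\le y+Cs\}$ within distance $Cy$ of $z$. Integrating in $z$ gives the first estimate. The second follows directly if $y\ge c/\xi$, and for smaller $y$ by monotonicity.
\end{proof}

\section{The second variation of the heat invariants}\label{sec:second}

In this section and the next, $\delta$ is small, $g_0$ is uniformly analytic and $g$ is a smooth metric. With $V=\delta^{-1/4}$, we assume that
\begin{equation}\label{hyp}
 \norm{g-g_0}_{C^{n+5}}\le\delta,\qquad\Vol(g_0)\le V,\qquad|a_k(g)|\le Vk!\quad(k\ge0).
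\end{equation}
All norms and operators refer to $g_0$. We consider only $n\le k\le\delta^{-1/4}$, and call a quantity {\bf harmless} if it is bounded by $C^kk!\,V$.

\subsection{The choice of gauge}
Define a function $q$ and a symmetric tensor $h$ by
\[
 d\!\Vol_g=(1+q)^{-1}d\!\Vol_{g_0},\qquad g^{-1}=(1+q)(g_0^{-1}+h).
\]
Then
\begin{equation}\label{P}
 \Delta_g=\Delta+P,\qquad P=B+q\Delta+qB,\qquad Bu=-\nabla_i(h^{ij}\nabla_ju).
\end{equation}
We put $f=(q,h,\dv h)$. The coefficients of $P$ are linear or quadratic in $f$ and contain no derivatives of $f$. We use DeTurck's harmonic map gauge, modulo low frequencies.

\begin{lemma}\label{lem:gauge}
After pulling $g$ back by a diffeomorphism, we may assume that $\dv h$ has frequency at most $C$ and that $\norm{(1+\Lambda)^{n+1}f}\le\delta^{1/2}$.
\end{lemma}

\begin{proof}
For a small vector field $Y$, let $h_Y$ be the tensor associated with $(\exp Y)^*g$. The map $Y\mapsto\dv h_Y$ is $C^1$ from a ball in $H^{n+3}$ to $H^{n+1}$. Its bounds are uniform, because $g_0$ has bounded geometry. When $g=g_0$, its derivative at $0$ is $\nabla^*\nabla-\Ric$.

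Let $\Pi$ be the spectral projection onto $\{\Lambda>C\}$. For large $C$, the compression of this derivative to the range of $\Pi$ has a uniformly bounded inverse. The inverse function theorem gives $Y=\Pi Y$ with $\Pi\dv h_Y=0$ and $\norm Y_{H^{n+3}}\le C\delta V^{1/2}$, and the bound on $f$ follows. Finally $\dv h_Y$ is smooth, so $Y$ is a $C^3$ solution of a smooth quasilinear elliptic system and is itself smooth.
\end{proof}

From now on $g$ is in this gauge. We will not use the first inequality in \eqref{hyp} again.

\subsection{Expansion in the perturbation}
Let $P_0$ be a multiplication operator and let $P_1,\dots,P_m$ be differential operators of order at most two. For $\sigma$ in the simplex $\{\sigma_i\ge0,\ \sigma_0+\dots+\sigma_m=1\}$, let $T_k(\sigma;P_0,\dots,P_m)$ be the coefficient of $t^k$ in the expansion of
\[
 (4\pi t)^{n/2}\,t^m\Tr\big(P_0e^{-\sigma_0t\Delta}P_1e^{-\sigma_1t\Delta}\cdots P_me^{-\sigma_mt\Delta}\big).
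\]
This expansion is uniform in $\sigma$, and is obtained by commuting all the heat operators to the right. A term with $j$ commutators is a polynomial of degree $j$ in $\sigma$. It contains $t^{m+j}$ and an operator of order at most $2m+j$, so it is $O(t^{j/2})$. Therefore
\begin{equation}\label{poly}
 \text{$T_k$ is a polynomial in $\sigma$ of degree at most $2k$.}
\end{equation}

The Duhamel series for $a_k(g)$ is infinite. The next lemma lets us cut it off.

\begin{lemma}\label{lem:duhamel}
Let $m_k=(3n+4)k$. There are $O(n)$-invariant functions $\chi_m(f)$, holomorphic and bounded by $C$ for $|f|\le c/k$, such that $\chi_m=1+O(|f|^3)$ near $0$ for $m\le2$, and
\begin{equation}\label{duhamel}
 a_k(g)=\sum_{m=0}^{m_k}(-1)^m\int T_k(\sigma;\chi_m(f),P,\dots,P)\,d\sigma_1\cdots d\sigma_m .
\end{equation}
\end{lemma}

\begin{proof}
Let $u_k(z,x)$ be the local heat coefficient of $\Delta+zP$ with respect to $d\!\Vol_{g_0}$. Regard $G=g^{-1}-g_0^{-1}$ as an endomorphism. By the symbol calculus \cite[Chapter 1]{Gilkey}, $u_k$ is the integral of a polynomial against the Gaussian defined by the principal symbol. This polynomial has degree at most $6k$ in the covector, and at most $4k$ in the coefficients of the operator and their derivatives. Hence
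\[
 \det(1+zG)^{3k+1/2}\,u_k(z,x)
\]
is a polynomial in $z$ of degree at most $m_k$, and so equals its Taylor polynomial of that degree.

Write $u_k(z,x)=\sum z^mu_{k,m}(x)$ and evaluate at $z=1$. We get $u_k(1,x)=\sum_{m\le m_k}\chi_mu_{k,m}$, where $\chi_m$ is $\det(1+G)^{-3k-1/2}$ times the Taylor polynomial of degree $m_k-m$ of $G\mapsto\det(1+G)^{3k+1/2}$. These functions have the stated properties. Duhamel's formula identifies $\int\chi_mu_{k,m}$ with the $m$th term of \eqref{duhamel}.
\end{proof}

Expand \eqref{duhamel} in powers of $f$. This is legitimate because $|f|\le C\delta^{1/2}$ is much smaller than $1/k$. Consider an operator $P'=\sum_{l\le2}p_l\cdot\nabla^l$ with $|p_l|\le C$. By \eqref{parametrix},
\begin{equation}\label{tadpole}
 \text{the coefficient of $t^k$ in $(4\pi t)^{n/2}\,t\Tr(P'e^{-t\Delta})$ is harmless.}
\end{equation}
So is $a_k(g_0)$. This accounts for the terms of degree zero and one, and for the quadratic term that comes from $qB$. Since $a_k(g)$ is harmless by assumption,
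\begin{equation}\label{split}
 Q_k+R_k\ \text{ is harmless.}
\end{equation}
Here $R_k$ is the sum of the terms of degree at least three, and $Q_k$ is the coefficient of $t^k$ in
\begin{equation}\label{Q}
 (4\pi t)^{n/2}\,\frac t2\int_0^t\Tr\big((B+q\Delta)e^{-s\Delta}(B+q\Delta)e^{-(t-s)\Delta}\big)\,ds .
\end{equation}

\subsection{Positivity of the quadratic term}

\begin{proposition}\label{prop:Q}
We have
\[
 \norm{\Lambda^kf}^2\le C\,\frac{(2k+1)!}{k!}\,|Q_k|+(Ck)^{2k}V .
\]
\end{proposition}

\begin{proof}
Consider the functions of $(s,s')$
\[
 F_0=\Tr(qe^{-s\Delta}qe^{-s'\Delta}),\quad
 F_1=\Tr(qe^{-s\Delta}Be^{-s'\Delta}),\quad
 F_2=\Tr(Be^{-s\Delta}Be^{-s'\Delta}).
\]
The integral in \eqref{Q} is that of $\pa_s\pa_{s'}F_0-2\pa_sF_1+F_2$ over $s+s'=t$. Each derivative may be replaced by $\pa_t$ outside the integral, at the cost of boundary terms of the form \eqref{tadpole}. Let $J_i$ be the coefficient of $t^k$ in
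\[
 (4\pi t)^{n/2}\,t^i\int_0^1F_i(\sigma t,\sigma't)\,d\sigma,\qquad\sigma'=1-\sigma .
\]
With $\nu=k-n/2$, we obtain, up to harmless terms,
\begin{equation}\label{QJ}
 2Q_k=\nu(\nu+1)J_0-2\nu J_1+J_2 .
\end{equation}

We now write the $F_i$ as Gaussian pairings. Let $\Psi=H_{\sigma t}(x_1,x_1')H_{\sigma't}(x_2,x_2')$. Each $F_i$ is an integral over $x_1=x_2=x$, $x_1'=x_2'=x'$. A factor $B$ at $x$ acts on $\Psi$ as $h^{ij}\nabla^1_i\nabla^2_j$, where the superscript indicates the variable. Put $Z=\sigma\nabla^1-\sigma'\nabla^2$ and $T=\nabla^1+\nabla^2$. Then
\[
 h^{ij}\nabla^1_i\nabla^2_j=h^{ij}\big(-Z_iZ_j+(\sigma-\sigma')T_iZ_j+\sigma\sigma'T_iT_j\big).
\]
As $T$ is a total derivative, integration by parts turns the last two terms into terms containing $\dv h$ or $\dv\dv h$, with at most one $Z$. We do the same at $x'$.

The operators $Z$ and $Z'$ are the derivatives in $v$ and $v'$, at zero, after the substitution
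\[
 x_1=\exp_x(\sigma v),\quad x_2=\exp_x(-\sigma'v),\quad
 x_1'=\exp_{x'}(\sigma v'),\quad x_2'=\exp_{x'}(-\sigma'v').
\]
With $\alpha=\sigma\sigma'$, this substitution gives
\[
 (4\pi t)^{n/2}\Psi\sim(4\pi\alpha t)^{-n/2}e^{-d(x,x')^2/4\alpha t}\;e^{-\psi/t}\,U(\sigma t,x_1,x_1')\,U(\sigma't,x_2,x_2'),
\]
\[
 \psi=\frac{d(x_1,x_1')^2-d(x,x')^2}{4\sigma}+\frac{d(x_2,x_2')^2-d(x,x')^2}{4\sigma'} .
\]
The function $\psi$ is holomorphic and bounded, uniformly in $\sigma$, and its linear terms in $(v,v')$ cancel. So $r$ derivatives of $e^{-\psi/t}$ at $v=v'=0$ produce a pole in $t$ of order at most $\lfloor r/2\rfloor$. Consequently $(4\pi t)^{n/2}t^iF_i$ is a sum of Gaussian pairings, with amplitudes bounded uniformly in $\sigma$. Those that involve a divergence have $A_0=0$.

When $x=x'$ we have $\psi=\frac14|v-v'|^2$ up to cubic terms. Hence the values of $A_0$ on the diagonal, for $i=0,1,2$, are the parallel forms
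\[
 qq',\qquad\tfrac12\,q\tr h',\qquad\tfrac14\tr h\tr h'+\tfrac12\langle h,h'\rangle .
\]

Apply Lemma~\ref{lem:pair} and integrate in $\sigma$. The numbers $\beta_k=\int_0^1\alpha^kd\sigma=k!^2/(2k+1)!$ satisfy $\beta_{k-b}\le6^b\beta_k$. Therefore the right side of \eqref{QJ} equals $(-1)^k\beta_k\gamma_k/k!$ times
\[
 \norm{\cX^k(\nu q-\tfrac12\tr h)}^2+\nu\norm{\cX^kq}^2+\tfrac12\norm{\cX^kh}^2
 +O(D^{-1})\big(k[q]+[h]+[\dv h]+[\dv\dv h]\big)^2 .
\]
Since $\nu\ge k/2$, the first three terms add up to at least $c\,(k^2\norm{\cX^kq}^2+\norm{\cX^kh}^2)$. Fix $D$, depending only on $n$, so large that they absorb the corresponding part of the error. Lemmas~\ref{lem:gauge} and \ref{lem:ext} and Cauchy's inequality give $[\dv h]+[\dv\dv h]\le(Ck)^k$. Hence
\[
 [f]^2\le\frac{Ck!}{\beta_k\gamma_k}|Q_k|+(Ck)^{2k}V .
\]
We conclude by \eqref{compare}, since $\gamma_k\le C^k$.
\end{proof}

\section{Higher variations and complex geodesic polygons}\label{sec:higher}

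We will compute $T_k$ by Laplace's method, as an integral over small closed geodesic polygons, and estimate it by giving the polygons a complex size.

\subsection{Euclidean polygons}
Fix $m\ge1$ and $\sigma$ in the open simplex. Let $\bbS$ be the unit sphere of the space
\[
 \Big\{\omega=(\omega_0,\dots,\omega_m)\in(\bbR^n)^{m+1}:\ \sum\sqrt{\sigma_i}\,\omega_i=0\Big\},
\]
which has dimension $N=nm$. A point $\omega\in\bbS$ defines a closed polygon with vertices $p_i=\sum_{j<i}2\sqrt{\sigma_j}\,\omega_j$. By the Cauchy--Schwarz inequality its length is at most $2$.

Let $e$ be a unit vector in the direction of a diameter of the polygon. Split each $\omega_i$ into its parts along $e$ and orthogonal to $e$, so that $\omega=\omega^\parallel+\omega^\perp$, and put $\theta=|\omega^\perp|$.

\begin{lemma}\label{lem:euclid}
The inequalities
\begin{equation}\label{center}
 |p_i-o|^2\le R^2-c\,\theta^2,\qquad0\le i\le m,
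\end{equation}
hold with $o=p_0$ and $R=1$. They also hold with $R=\frac12$ for some point $o$ in the convex hull of the polygon.
\end{lemma}

\begin{proof}
Write the diameter as $1-\tau$. The projection of the polygon to $\bbR e$ has length between $2(1-\tau)$ and $2|\omega^\parallel|$. So $\tau\ge\theta^2/2$, which gives the first claim.

Suppose $\tau\le1/5$, and let $o$ be the midpoint of the diameter. The distances from a vertex to the two ends of the diameter are at most $1-\tau$, and their sum is at most $1+\tau$. The parallelogram law gives
\[
 |p_i-o|^2\le\tfrac14(1-\tau)^2+2\tau^2\le\tfrac14-\tfrac1{20}\tau .
\]
If $\tau>1/5$, let $o$ be the barycenter with respect to arc length. Then
\[
 |p_i-o|\le\int_0^1\min(s,1-\tau)\,ds=\tfrac12-\tfrac12\tau^2\le\tfrac12-\tfrac1{50}.\qedhere
\]
\end{proof}

\subsection{Complex polygons}
Let $FM$ be the orthonormal frame bundle of $g_0$. For $v\in\bbR^n$, let $\Phi_v(u)$ be the parallel transport of the frame $u$ along $s\mapsto\exp(s\,uv)$, $0\le s\le1$. The maps $\Phi_v$ preserve the natural measure on $FM$.

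Let $u$ be a frame at $z$, let $\omega\in\bbS$, and let $(o,R)$ be one of the two choices in Lemma~\ref{lem:euclid}. For small $\zeta\in\mathbb C$ and $\eta\in\mathbb C^n$ set
\begin{equation}\label{develop}
 u_0=\Phi_{\zeta(p_0-o)}(u),\qquad u_{i+1}=\Phi_{v_i}(u_i),\qquad
 v_i=2\sqrt{\sigma_i}\,\zeta\omega_i+2\sigma_i\eta .
\end{equation}
Let $x_i$ be the base point of the frame $u_i$, in the complex chart centered at $z$.

These frames solve a holomorphic differential equation along a path of total length $O(|\zeta|+|\eta|)$. So they are holomorphic in $(\zeta,\eta)$, with bounds independent of $m$ and $\sigma$, and
\[
 x_{m+1}-x_0=2\eta+O(|\zeta|^2+|\eta|^2).
\]
By the implicit function theorem, the polygon closes up for a unique small $\eta=\eta(\zeta)$, which is holomorphic and $O(|\zeta|^2)$. We make this choice of $\eta$. In place of $\zeta$ we may use the holomorphic coordinate $\eps=\zeta+O(\zeta^3)$ defined by
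\[
 \eps^2=\zeta^2+\eta\cdot\eta=\sum_i\frac{v_i\cdot v_i}{4\sigma_i}.
\]

\begin{lemma}\label{lem:complex}
There is $\rho_0=\rho_0(n)>0$ such that, for $|\eps|\le\rho_0$ and all $i$,
\[
 \hgt(x_i)\le R|\eps|,\qquad|x_i|\le2R|\eps| .
\]
\end{lemma}

\begin{proof}
The second inequality follows from $x_i=\zeta(p_i-o)+O(|\zeta|^2)$. Let $\gamma$ be the geodesic with $\dot\gamma(0)=ue$. If $\theta=0$, then $\eta=0$ and $x_i=\gamma(\zeta\,e\cdot(p_i-o))$, so Lemma~\ref{lem:gauss} gives the first inequality.

If $\theta>0$, multiply $\omega^\perp$, and the part of $p_0-o$ orthogonal to $e$, by $s/\theta$. Both have size $O(\theta)$. So \eqref{develop} gives a family of closed polygons that is holomorphic in $|s|\le2$, with uniform bounds. At $s=\theta$ it is the given polygon, and at $s=0$ it lies on $\gamma$ and has $\eta=0$. By Schwarz' lemma $|\eta|\le C|\zeta|^2\theta$ at $s=\theta$, and hence
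\begin{equation}\label{zetaeps}
 |\zeta|^2\le|\eps|^2(1+C|\eps|^2\theta^2).
\end{equation}

For real $s$, consider
\[
 \varphi(s)=\hgt(x_i(s))^2-(\operatorname{Im}\zeta)^2\,|p_i(s)-o(s)|^2 .
\]
We have $\varphi(0)=0$, and $|\varphi''|\le C|\zeta|^3$ on $[0,1]$ by \eqref{height}. We claim that $\varphi'(0)=0$. The second term of $\varphi$ is even in $s$. So, by Lemma~\ref{lem:gauss}, it suffices to show that the numbers $\lambda_i=\langle\pa_sx_i,\dot\gamma\rangle|_{s=0}$ vanish.

These numbers are holomorphic in $\zeta$, so we may take $\zeta$ real. At $s=0$ all increments are parallel to $e$, and the variation of an orthonormal frame is skew-symmetric. The tangential part of the Jacobi equation therefore gives
\[
 \lambda_0=0,\qquad\lambda_{i+1}-\lambda_i=e\cdot\pa_sv_i=2\sigma_i\,e\cdot\pa_s\eta .
\]
As the polygons are closed, $\lambda_{m+1}=\lambda_0$. Thus $e\cdot\pa_s\eta=0$ and all the $\lambda_i$ vanish, as claimed.

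It follows that $|\varphi(\theta)|\le C|\zeta|^3\theta^2$. With \eqref{center} and \eqref{zetaeps},
\[
 \hgt(x_i)^2\le|\eps|^2(1+C|\eps|^2\theta^2)(R^2-c\,\theta^2+C|\eps|\theta^2)\le R^2|\eps|^2 .\qedhere
\]
\end{proof}

\subsection{The multilinear estimate}
Let $\ell\ge3$. Given $\xi_1,\dots,\xi_\ell\ge1$, of which $\xi_1\ge\xi_2$ are the two largest, set
\[
 \Xi=\min\Big(\frac12\sum_{j\ge1}\xi_j,\ \sum_{j\ge2}\xi_j\Big).
\]
Then
\begin{equation}\label{Xi}
 \xi_2\le\Xi\le\ell\xi_2,\qquad\sum_j\min(\xi_j,\Xi)=2\Xi .
\end{equation}

\begin{proposition}\label{prop:multi}
Let $f_j$ have frequency at most $\xi_j$, for $1\le j\le\ell$, and let $m\le m_k$. Distribute the $f_j$ among operators $P_0,\dots,P_m$. Suppose that each $P_i$ has the form $\mu_i\cdot\nabla^{l_i}$, with $l_0=0$ and $l_i\le2$, where $\mu_i$ is a parallel multilinear expression, of norm at most one, in the $f_j$ assigned to $P_i$. Then, on the whole simplex,
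\[
 |T_k(\sigma;P_0,\dots,P_m)|\le k^{C(m+\ell)}\frac{k!}{(2k)!}\max(\Xi,Ck)^{2k}\,
 \norm{f_1}\norm{f_2}\prod_{j\ge3}\xi_j^n\norm{f_j}.
\]
\end{proposition}

\begin{proof}
The case $m=0$ follows from \eqref{parametrix} and Lemma~\ref{lem:ext}, so let $m\ge1$. By \eqref{poly} and Chebyshev's inequality on rays from the barycenter, the supremum of $|T_k|$ drops by at most a bounded factor when the simplex is shrunk by the ratio $1-k^{-2}$. We may therefore assume that $\sigma_i\ge ck^{-3}$ for all $i$.

If $\xi_1\le\Xi$, we use the center $o$ with $R=\frac12$. If $\xi_1>\Xi$, we permute the factors of the trace cyclically so that $f_1$ occurs at the vertex $x_0$, and use $o=p_0$, $R=1$. In that case $x_0=z$ stays real.

The trace is the integral of a product of $m+1$ kernels over $(x_0,\dots,x_m)\in M^{m+1}$, and only a neighborhood of the diagonal contributes to its expansion. We change variables in three steps. First, parametrize that neighborhood by a frame $u_0$ at $x_0$, a point $\omega\in\bbS$ and $\zeta\ge0$, as in \eqref{develop}. Second, for fixed $(\omega,\zeta)$, make the measure preserving substitution $u_0=\Phi_{\zeta(p_0-o)}(u)$. Third, for fixed $(u,\omega)$, pass from $\zeta$ to $\eps$. By \eqref{parametrix}, $T_k$ is then the coefficient of $t^k$ in the expansion of
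\[
 \int_\bbS\int_{FM}\int_0^{\rho_0}(\pi t)^{-N/2}e^{-\eps^2/t}\,\mathcal J
 \prod_{i=0}^m\big(\mu_i(x_i)\cdot A^i\big)\,\eps^{N-1}d\eps\,du\,d\omega .
\]
Here $\mathcal J$ collects the Jacobians of the exponential maps, of the closing condition and of the passage from $\zeta^{N-1}d\zeta$ to $\eps^{N-1}d\eps$. It is holomorphic in $|\eps|\le\rho_0$ and bounded by $C^m$.

The factor $A^i$ is what remains of $t\nabla^{l_i}H_{\sigma_it}(x_i,x_{i+1})$ when the Gaussian is removed. At the vertex that carries the multiplication operator, the factor $t$ is absent. A negative power of $t$ arises only when two derivatives fall on the Gaussian, and then it comes with $v_i\otimes v_i=O(\eps^2)$. Thus
\[
 A^i=\sum_{a=0}^1\sum_{b\ge0}(\eps^2/t)^a(\sigma_it)^bA^i_{a,b}(\eps),\qquad|A^i_{a,b}|\le k^CC^bb!,
\]
with holomorphic coefficients. Multiply these series and use $\sum\sigma_i=1$. We get
\[
 \mathcal J\prod_i(\mu_i(x_i)\cdot A^i)=\sum_{a\le m}\sum_{b\ge0}(\eps^2/t)^at^bA_{a,b}(\eps),\qquad
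 |A_{a,b}|\le k^{Cm}C^bb!\prod_i|\mu_i(x_i)| .
\]
The term $(a,b)$ contributes to $T_k$ through the Taylor coefficient of $\eps^{2(k-b)}$ in $A_{a,b}$. This coefficient is integrated in $u$, averaged in $\omega$, and multiplied by the Gaussian moment
\[
 (N/2)_{k-b+a}\le k^{Cm}(k-b)! .
\]

We estimate the Taylor coefficient on the circle $|\eps|=\rho=\min(\rho_0,2k/\Xi)$. By Lemma~\ref{lem:complex}, on this circle each $f_j$ is bounded by $(f_j)^*_{R\rho}(z)$. When $R=1$ we use instead that $f_1$ is evaluated at $z$. Integrate in $u$, taking $f_1,f_2$ in $L^2$ and the other factors in $L^\infty$, and apply Lemma~\ref{lem:ext}. In both cases the exponentials multiply to $e^{\rho\Xi}$, and $\rho\xi_j\le2k$ for each factor to which the lemma is applied. Hence
\[
 |T_k|\le k^{C(m+\ell)}\rho^{-2k}e^{\rho\Xi}\Big(\sum_{b=0}^k(k-b)!\,b!\,(C\rho^2)^b\Big)
 \norm{f_1}\norm{f_2}\prod_{j\ge3}\xi_j^n\norm{f_j}.
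\]
If $\rho_0$ is small, the sum is at most $2\,k!$. Finally, Stirling's formula gives
\[
 \rho^{-2k}e^{\rho\Xi}\le\frac{Ck}{(2k)!}\max(\Xi,2k/\rho_0)^{2k}.\qedhere
\]
\end{proof}

Return to $f=(q,h,\dv h)$. Let $\xi$ run over the numbers $(1+1/k)^i$, $i\ge0$. Write $f=\sum f_\xi$, where $f_\xi$ is the part of $f$ with $\Lambda$ in $(\xi/(1+1/k),\xi]$, or in $[0,1]$ if $\xi=1$. We will use
\begin{equation}\label{schur}
 \sum_\xi\xi^{-1}\le2k,\qquad
 \sum_{\xi_1\ge\xi_2}\frac{\xi_2}{\xi_1}\,c_{\xi_1}c_{\xi_2}\le2k\sum_\xi c_\xi^2 .
\end{equation}

\begin{corollary}\label{cor:main}
There is $C_0=C_0(n)$ such that, for $n\le k\le\delta^{-1/4}$,
\begin{equation}\label{main}
 \norm{\Lambda^kf}^2\le(C_0k)^{2k}V+\sum_{\ell\ge3}k^{C\ell}\sum\max(\Xi,C_0k)^{2k}\,
 \norm{f_{\xi_1}}\norm{f_{\xi_2}}\prod_{j=3}^\ell\xi_j^n\norm{f_{\xi_j}} .
\end{equation}
The inner sum is over $\xi_1\ge\xi_2\ge\max(\xi_3,\dots,\xi_\ell)$.
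\end{corollary}

\begin{proof}
By Cauchy's inequality and polarization, the part of $\chi_m$ of degree $j$ is a multilinear form of norm at most $C(Ck)^j$. So the part of $R_k$ of degree $\ell$ is a combination of terms as in Proposition~\ref{prop:multi}, with $m\le\min(\ell,m_k)$ and with coefficients of total size at most $k^{C\ell}$. Locating the two largest frequencies costs a factor $\ell^2$. Now combine \eqref{split} with Propositions~\ref{prop:Q} and \ref{prop:multi}.
\end{proof}

\section{Quasi-analyticity of the curvature}\label{sec:qa}

\subsection{Improving an analytic approximation}

\begin{proposition}\label{prop:improve}
There are $\delta_0,c_0,\vartheta\in(0,1)$, depending only on $n$, with the following property. Suppose that $g_0$ is uniformly analytic and that \eqref{hyp} holds with $\delta\le\delta_0$. Then there are a diffeomorphism $\phi$ and a metric $g_1$ such that $\vartheta^{-2}g_1$ is uniformly analytic, and \eqref{hyp} holds for the pair $\vartheta^{-2}\phi^*g$, $\vartheta^{-2}g_1$ with $\exp(-\delta^{-c_0})$ in place of $\delta$.
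\end{proposition}

\begin{proof}
Take $\phi$ from Lemma~\ref{lem:gauge}. For a small constant $y=y(n)$, to be chosen, put
\[
 e_0=\norm f,\qquad e_j=(ey/j)^j\norm{\Lambda^jf}.
\]
We will show that $e_j\le\delta^{1/4}$ for all $j$ up to a negative power of $\delta$.

{\em Step 1: logarithmically many derivatives.}
Take $k=k_1=\lfloor\frac1{10}\log(1/\delta)\rfloor$ in \eqref{main}. We have $\Xi^{2k}\le\ell^{2k}\xi_1^k\xi_2^k(\xi_2/\xi_1)$ and $\sum_\xi\xi^n\norm{f_\xi}\le Ck\delta^{1/2}$. Using \eqref{schur} and $\ell\le3^{\ell-2}$, we bound the double sum in \eqref{main} by
\[
 \sum_{\ell\ge3}\big(9^kk^C\delta^{1/2}\big)^{\ell-2}\big(\norm{\Lambda^kf}^2+(Ck)^{2k}\big).
\]
Since $9^{k_1}\le\delta^{-1/4}$, the terms containing $\norm{\Lambda^kf}^2$ can be absorbed on the left. Since $\delta^{-1}\le C^{k_1}$, the result can be written as $\norm{\Lambda^{k_1}f}\le\delta^{1/2}(C_1k_1)^{k_1}$. Interpolating with $\norm f\le\delta^{1/2}$, we find, if $y\le1/C_1$,
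\[
 e_j\le\delta^{1/2}(eyC_1k_1/j)^j\le\delta^{1/2}e^{yC_1k_1}\le\delta^{1/4},\qquad j\le k_1 .
\]
We now fix $y\le\min(1,1/C_1)$ with $eyC_0\le e^{-10}$. Then
\begin{equation}\label{ychoice}
 (eyC_0)^{2k}V\le\tfrac12\delta^{1/2}\qquad\text{for }k>k_1 .
\end{equation}

{\em Step 2: weights.}
For $k>k_1$ define
\[
 w_k(\xi)=\exp\int_0^\xi\min(y,k/s)\,ds,\qquad E_k=\norm{w_k(\Lambda)f},
\]
and similarly for smaller indices. Thus $w_k(\xi)=e^{y\xi}$ for $\xi\le k/y$, and $w_k(\xi)=(ey\xi/k)^k$ beyond. It follows that
\[
 (ey\xi/k)^k\le w_k(\xi),\qquad E_k\le e\sum_{j\le k}e_j,\qquad w_k\big((1+1/k)\xi\big)\le e\,w_k(\xi).
\]
Moreover $(y\xi/k)^p\le w_k(\xi)/w_{k-p}(\xi)\le\xi^p$ for $\xi\ge1$ and $p<k$.

Take $p=n+2$. The function $\log w_{k-p}$ is concave, increasing and zero at $0$. By \eqref{Xi} this implies $w_{k-p}(\Xi)^2\le\prod_jw_{k-p}(\xi_j)$. Since also $\Xi\le\ell\xi_2$ and $eyC_0\le1$, we get
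\begin{align*}
 (ey/k)^{2k}\max(\Xi,C_0k)^{2k}&\le w_k(\Xi)^2\le(\ell\xi_2)^{2p}\prod_{j\ge1}w_{k-p}(\xi_j)\\
 &\le k^C\ell^{2p}\,\frac{\xi_2}{\xi_1}\,w_k(\xi_1)w_k(\xi_2)\prod_{j\ge3}w_{k-p}(\xi_j).
\end{align*}
In addition $\xi^nw_{k-p}(\xi)\le k^C\xi^{-1}w_{k-1}(\xi)$. Insert these bounds in \eqref{main} and use \eqref{schur} and \eqref{ychoice}. The result is
\begin{equation}\label{rec}
 e_k^2\le\tfrac12\delta^{1/2}+E_k^2\sum_{\ell\ge3}(k^CE_{k-1})^{\ell-2}.
\end{equation}

{\em Step 3: induction.}
Let $k_2=\lceil\delta^{-2c_0}\rceil$, with $c_0$ small. Suppose that $k_1<k\le k_2$ and that $e_j\le\delta^{1/4}$ for $j<k$. Then $E_{k-1}\le ek\delta^{1/4}$ and $E_k\le ek\delta^{1/4}+e\,e_k$. So \eqref{rec} gives
\[
 e_k^2\le\tfrac12\delta^{1/2}+k^C\delta^{1/4}(\delta^{1/2}+e_k^2).
\]
If $c_0$ and $\delta_0$ are small, then $k^C\delta^{1/4}\le\frac14$, and hence $e_k\le\delta^{1/4}$. By induction, $E_{k_2}\le\delta^{1/8}$.

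{\em Step 4: the new approximation.}
Let $q'$ and $h'$ be the parts of $q$ and $h$ of frequency at most $k_2/y$, and define $g_1$ by $g_1^{-1}=(1+q')(g_0^{-1}+h')$. Apply Lemma~\ref{lem:ext} to frequency bands of width one. It shows that $q'$ and $h'$ are $O(E_{k_2})$ at all points of height at most $y/2$. Therefore $\vartheta^{-2}g_1$ is uniformly analytic for some $\vartheta=\vartheta(n)$.

On the discarded frequencies $w_{k_2}(\xi)=e^{k_2}(y\xi/k_2)^{k_2}$. So the Sobolev inequality gives
\[
 \norm{\phi^*g-g_1}_{C^{n+5}}\le k_2^Ce^{-k_2},
\]
which is much smaller than $\exp(-\delta^{-c_0})$. Rescaling multiplies the volume by $\vartheta^{-n}$ and $a_k$ by $\vartheta^{2k-n}$, so the remaining conditions in \eqref{hyp} hold as well.
\end{proof}

\subsection{Unique continuation}

\begin{theorem}\label{thm:qa}
Let $(M,g)$ be a smooth closed connected Riemannian manifold whose heat invariants satisfy \eqref{growth}. Then there is a constant $C_g$ such that, along every unit speed geodesic $\gamma$,
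\[
 |\nabla_{\dot\gamma}^{\,j}\Rm|\le(C_g\,j\log j)^j,\qquad j\ge2 .
\]
In particular, if $g$ has constant curvature on a non-empty open set, then it has constant curvature on $M$.
\end{theorem}

\begin{proof}
In this proof constants may depend on $g$. Choose an auxiliary uniformly analytic metric on $M$; any analytic metric is one after rescaling. Let $g_0$ be the part of the tensor $g$ of frequency at most $L$ with respect to it. As $g$ is smooth, $g-g_0=O(L^{-\infty})$ in $C^{n+5}$. By Lemma~\ref{lem:ext}, $g_0$ is $O(L^n)$ on complex balls of radius $c/L$, so it is nearly constant on those of radius $L^{-n-2}$. Hence $r^{-2}g_0$ is uniformly analytic for $r=L^{-n-3}$ and $L$ large.

The volume of $r^{-2}g$ is $O(r^{-n})$, and for small $r$ its heat invariants are bounded by $Ar^{-n}k!$. Fix $N_0>\max(4n,2/c_0)$. For all small $r$, the pair $r^{-2}g$, $r^{-2}g_0$ then satisfies \eqref{hyp} with $\delta=r^{N_0}$. Apply Proposition~\ref{prop:improve} twice. Up to a diffeomorphism, $(\vartheta^2r)^{-2}g$ is within $\exp(-e^{c_0/r^2})$, in $C^{n+5}$, of a uniformly analytic metric.

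Let $F(s)$, $|s|\le1$, be the array of components of $\Rm_g$ in a parallel orthonormal frame along $\gamma$. Let $F_r$ be the corresponding array for the approximating metric, scaled back, with the same initial point and the orthonormalized initial frame. In the rescaled metrics the geodesics have length $O(1/r)$, so Gronwall's inequality costs a factor $e^{C/r}$. For small $r$ we obtain
\[
 |F-F_r|\le\exp(-e^{1/r})\quad\text{on }[-1,1].
\]
By uniform analyticity, $F_r$ is holomorphic and $O(r^{-2})$ in the strip $|\operatorname{Im}s|\le cr$.

By the two constants theorem, $|F_{r/2}-F_r|\le Cr^{-2}\exp(-c\,e^{1/r})$ within distance $c'r$ of $[-\frac12,\frac12]$. Sum over $r=2^{-i}$ and apply Cauchy's inequality:
\[
 |F^{(j)}(0)|\le j!\sum_{i\ge0}(C2^i)^{j+2}\exp(-c\,e^{2^i})\le j!\,(C\log j)^{j+2}.
\]
For the last step, split the sum at $2^i=2\log j$; beyond that point $e^{2^i}\ge j\,e^{2^{i-1}}$. The constants do not depend on $\gamma$, so the estimate of the theorem follows.

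Since $\sum1/(j\log j)=\infty$, the Denjoy--Carleman theorem shows that $F$ is constant on $\bbR$ if it is constant on an interval. Every point of $M$ lies on a geodesic that starts in a given open set, and the last assertion follows.
\end{proof}

This already has a consequence for closed manifolds: an analytic metric cannot be changed locally in a way that preserves its spectrum.

\begin{corollary}
Let $(M,g)$ and $(M',g')$ be closed, connected and isospectral, with $g$ smooth and $g'$ real analytic. If they contain isometric non-empty open sets, then $g$ is real analytic and their universal covers are isometric.
\end{corollary}

\begin{proof}
Both metrics satisfy \eqref{growth}. Let $p$ and $p'$ be corresponding points of the two open sets. By Theorem~\ref{thm:qa}, the curvature components agree along all corresponding geodesics from $p$ and $p'$. The Jacobi equation then gives $\exp_p^*g=\exp_{p'}^*g'$. Every point of $M$ is the image of a regular point of $\exp_p$ for some such $p$, so $M$ is everywhere locally isometric to $M'$. Finally, a local isometry between complete simply connected analytic manifolds extends to a global one.
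\end{proof}

\section{Resonances and constant curvature}\label{sec:res}

Let $X$ be a compact perturbation of a closable $X_0$. Embed a neighborhood of $K_0$ isometrically in a closed connected manifold $M_0$ of curvature $\kappa$. Let $M$ be the closed connected manifold obtained from $M_0$ by replacing $K_0$ with $K$. Since the heat coefficients are local,
\begin{equation}\label{closeup}
 a_k(M)=a_k(M_0)+a_k(X,X_0).
\end{equation}

\begin{theorem}\label{thm:rigid}
Let $X$ be a compact perturbation of a closable manifold $X_0$ of curvature $\kappa$, in any dimension $n\ge2$. Suppose that $|a_k(X,X_0)|\le A^{k+1}k!$ for some $A$ and all $k$. Then $X$ has constant curvature $\kappa$. If $X_0$ is $\bbR^n$ or $\bbH^n$, then $X$ is isometric to $X_0$.
\end{theorem}

\begin{proof}
The metric of $M_0$ is analytic, so $M$ satisfies \eqref{growth} by \eqref{closeup}. It has curvature $\kappa$ on the non-empty open set $M\setminus K$. By Theorem~\ref{thm:qa} it has curvature $\kappa$ on $K$ as well.

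Let $X_0$ be $\bbR^n$ or $\bbH^n$. Then $X_0$ is the universal cover of $X$. Choose an open set $\Omega\subset X$ that is isometric to the exterior of a ball in $X_0$. Each component of its preimage maps onto that exterior by a local isometry, which must be the restriction of an isometry of $X_0$. So each component is the exterior of a ball and projects injectively. Any two such exteriors meet. Hence the covering has one sheet.
\end{proof}

The $a_k(X,X_0)$ are the short time coefficients of the difference of the renormalized heat traces of $X$ and $X_0$. So the renormalized heat trace detects constant curvature in this class, in every dimension.

We turn to resonances, that is, to the poles of the meromorphically continued resolvent, counted with multiplicity. If $X_0=\bbR^n$ with $n$ odd, the resolvent is $(\Delta-\lambda^2)^{-1}$, $\lambda\in\mathbb C$. If $X_0$ is convex cocompact hyperbolic, it is $(\Delta-s(n-1-s))^{-1}$, $s\in\mathbb C$. Let $\Theta(t)$ be the difference of the regularized traces of $\cos(t\sqrt{\Delta-\mu})$ on $X$ and on $X_0$, where $\mu=0$ and $\mu=(n-1)^2/4$ respectively.

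The Poisson formula states that, as a distribution on $t>0$, $2\Theta$ is a sum of exponentials over the resonances. In the Euclidean case it is $\sum e^{-i\lambda t}$, up to a constant coming from $\lambda=0$ \cite{Melrose,SjZ}. In the hyperbolic case it is the sum of $e^{(s-(n-1)/2)t}$ over the resonances of $X$, minus the same sum for $X_0$; see \cite{Borthwick} and \cite[\S2]{BP}.

\begin{theorem}\label{thm:res}
Let $X$ be a compact perturbation of $X_0$.
\begin{itemize}
\item[(i)] Suppose that $X_0=\bbR^n$ with $n\ge3$ odd. Then $X$ has infinitely many resonances, unless it is isometric to $\bbR^n$.
\item[(ii)] Suppose that $X_0$ is a closable convex cocompact hyperbolic manifold, and that the resonances of $X$ and $X_0$ agree up to finitely many. Then $X$ is hyperbolic. If $X_0=\bbH^n$, then $X$ is isometric to $\bbH^n$.
\end{itemize}
\end{theorem}

\begin{proof}
In case (i), assume that there are finitely many resonances. In both cases $\Theta$ then agrees on $t>0$ with a finite sum of exponentials. Write this sum as $\sum_j\Theta_jt^j$, where $|\Theta_j|\le A^{j+1}$ for some $A$.

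By finite propagation speed, near $t=0$ the even distribution $\Theta$ is also the difference of the wave traces of $M$ and $M_0$. There it equals $\sum\Theta_j|t|^j$ plus a finite combination of even derivatives of the Dirac mass. Now use the identity
\[
 e^{-t(\Delta-\mu)}=(4\pi t)^{-1/2}\int_\bbR e^{-\tau^2/4t}\cos(\tau\sqrt{\Delta-\mu})\,d\tau
\]
on $M$ and on $M_0$. Values of $\tau$ away from zero contribute $O(t^\infty)$ to the traces. Up to finitely many negative powers of $t$, we find
\[
 e^{\mu t}\big(\Tr e^{-t\Delta_M}-\Tr e^{-t\Delta_{M_0}}\big)\sim
 \pi^{-1/2}\sum_{j\ge0}2^j\,\Gamma\Big(\frac{j+1}2\Big)\,\Theta_j\,t^{j/2}.
\]
Multiply by $(4\pi t)^{n/2}e^{-\mu t}$ and compare coefficients. By \eqref{closeup}, we get $|a_k(X,X_0)|\le(A')^{k+1}k!$ for some $A'$ and all $k$. Theorem~\ref{thm:rigid} now gives both statements.
\end{proof}

\end{document}
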